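# Every cuspidal GL(2) L-function over ℚ has a positive proportion of simple zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a holomorphic or Maass newform of any weight, level and nebentypus. We prove unconditionally that a positive proportion of the zeros of $L(s,f)$ are simple and lie on the critical line. Thus there are $\gg T\log T$ simple zeros up to height $T$. The best previous unconditional bound was $\Omega(T^{1/5-\varepsilon})$, at level one, and a positive proportion was not known even under the generalised Riemann hypothesis. The proof combines pair correlation with Levinson's method through the parity of the multiplicities, and uses a new mean value theorem with a longer mollifier.

## 1. Introduction

A zero $\rho$ of an $L$-function is simple exactly when $L'(\rho)\ne0$. This is a main reason for studying discrete means such as $\sum\zeta'(\rho)$, which was evaluated by Conrey, Ghosh and Gonek and expanded fully for all derivatives by Hughes and Pearce-Crump [HP]. For $\zeta(s)$, a positive proportion of simple zeros has been known since the 1970s [Le, HB], and the proportion now exceeds $2/3$ [AF, La].

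In degree two, weighted sums of $L'(\rho)$ have remained the main tool, and much less is known. There are $\asymp T\log T$ zeros up to height $T$. The following lower bounds are known for the number of simple ones.

- Conrey and Ghosh [CG] obtained $\Omega(T^{1/6-\varepsilon})$ for Ramanujan's $\Delta$.
- Booker [Bo] obtained infinitely many for every holomorphic newform. Booker, Cho and Kim [BCK] extended this to Maass forms.
- For holomorphic newforms, de Faveri [dF] obtained $\Omega(T^{1/5-\varepsilon})$ at level one and $\Omega(T^{2/27-\varepsilon})$ at any level. Pearce-Crump [PC] recently improved $2/27$ to $4/35$.
- Assuming the generalised Riemann hypothesis, Milinovich and Ng [MN] obtained $\gg T(\log T)^{-\varepsilon}$ for holomorphic newforms.

Positive proportions were known for weaker properties. At level one, Hafner [Ha] found a positive proportion of zeros of odd order on the critical line, and Farmer [Fa] a positive proportion of order at most three. Andersen and Thorner [AT], improving on Bernard [Be], showed for trivial nebentypus that at least $6.96\%$ of the zeros lie on the line.

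Let $f$ be a cuspidal newform, holomorphic or Maass, of any weight, level and nebentypus. Write $L(s)=L(s,f)$, normalised to have critical line $\Re s=\frac12$. Among the nontrivial zeros $\rho=\beta+i\gamma$ with $T<\gamma\le2T$, let

- $N$ be the number of zeros, counted with multiplicity;
- $N^{d}$ be the number of distinct zeros;
- $N^{s}$ be the number of simple zeros;
- $N_0^{s}$ be the number of simple zeros on the critical line;
- $N^{\rm odd}$ be the number of distinct zeros of odd order on the critical line.

**Theorem 1.** *For all sufficiently large $T$,*
$$N^{s}>\frac{N}{48},\qquad N_0^{s}>\frac{N}{222},\qquad N^{\rm odd}>\frac{N}{12},\qquad N^{d}>\frac{23}{48}N .$$
*In particular, $L(s)$ has $\gg_f T\log T$ simple zeros on the critical line with $0<\gamma\le T$.*

Twisting by $|\det|^{i\tau}$ only translates the zeros. So the theorem covers every unitary cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A_{\mathbb Q})$, and in particular the $L$-function of every elliptic curve over $\mathbb Q$. The third inequality also improves the known proportion of zeros on the line.

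### The method

Each of the two classical methods fails in degree two. Suppose for the moment that all zeros lie on the line. Montgomery's method [Mo] gives $\sum m_\rho^2\le(\frac{13}6+o(1))N$, where the sum is over distinct zeros and $m_\rho$ is the multiplicity. Since $\frac{13}6>2$, every zero could be double. Levinson's method detects simple zeros when it is run with a first-order differential operator [HB]. With the short mollifiers available in degree two it needs operators of higher order.

The two failures are complementary. Levinson's method with an operator of any order still counts distinct zeros of *odd* order (Proposition 7). Pair correlation gives $\sum m_\rho(m_\rho-2)\le(\frac16+o(1))N$. If there were only $o(N)$ simple zeros, this would force $N^{\rm odd}\le(\frac1{18}+o(1))N$. So it suffices for Levinson's method to give more than $\frac1{18}$.

To handle zeros off the line we use the linear-algebra idea of [AF] (credited there to Claude), in the nested-subspace form due to Lamzouri [La]. Section 3 proves a version that sees parity. The threshold for simple zeros remains $\frac1{18}$, and the threshold for simple zeros on the line is $\frac1{13}$.

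The constant of [AT] lies between these thresholds. To pass the second, we lengthen the mollifier from their $T^{25/128-\varepsilon}$ to $T^{25/107-\varepsilon}$ (Theorem 6). The gain comes from averaging the exceptional spectrum over the level, using a theorem of Deshouillers and Iwaniec.

## 2. Notation and standard facts

Put $\mathcal L=2\log T$ and $\theta=7/64$. For a meromorphic function $F$ write $\bar F(s)=\overline{F(\bar s)}$. Implied constants may depend on $f$, on $\varepsilon$, on the arbitrary large constant $A$, and on fixed auxiliary functions. Let $q_0$ be the level of $f$, and write
$$L(s)=\sum_n\frac{\lambda(n)}{n^s}=\prod_p\prod_{j=1}^2\Big(1-\frac{\alpha_j(p)}{p^s}\Big)^{-1},\qquad \frac1{L(s)}=\sum_n\frac{\mu_f(n)}{n^s},\qquad -\frac{L'}{L}(s)=\sum_n\frac{\Lambda_f(n)}{n^s}.$$
We use the following facts; see [IK, Ch. 5].

**Functional equation.** Put $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$ and $L_\infty(s)=q_0^{s/2}\Gamma_{\mathbb R}(s+\mu_1)\Gamma_{\mathbb R}(s+\mu_2)$. Then $\Lambda=L_\infty L$ is entire, and $\Lambda(s)=\epsilon_f\bar\Lambda(1-s)$ with $|\epsilon_f|=1$. The zeros of $\Lambda$ lie in $0\le\beta\le1$ and are invariant, with multiplicity, under $\rho\mapsto1-\bar\rho$. There are $O(\log(|t|+2))$ of them with $|\gamma-t|\le1$, and $N\sim T\mathcal L/2\pi$.

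Put $X(s)=\epsilon_f\bar L_\infty(1-s)/L_\infty(s)$. For $s=\sigma+it$ with $\sigma$ bounded and $t\asymp T$, Stirling's formula gives
$$\frac{X'}{X}(s)=-\mathcal L+O(1),\qquad \Big(\frac{X'}X\Big)^{(j)}(s)\ll_j T^{-j}\quad(j\ge1).\tag{2.1}$$

**Kim–Sarnak bounds** [KS]. We have $|\alpha_j(p)|\le p^\theta$ and $\Re\mu_j\ge-\theta$. Every Maass cusp form of weight zero on $\Gamma_0(q)$ has eigenvalue at least $\frac14-\theta^2$.

**Rankin–Selberg theory.** The product
$$D(s)=\prod_{p\nmid q_0}\prod_{i,j}\big(1-\alpha_i(p)\overline{\alpha_j(p)}p^{-s}\big)^{-1}$$
converges absolutely for $\sigma>1$. It continues to $\sigma>\frac12$ with polynomial growth, and its only pole there is a simple pole at $s=1$. Its logarithm has nonnegative coefficients, so $|D(s)|^{\pm1}\le D(\sigma)$ for $\sigma>1$.

It follows that $\sum|\lambda(n)|^2n^{-\sigma}$ and $\sum|\mu_f(n)|^2n^{-\sigma}$ converge for $\sigma>1$. Since $\theta<\frac14$, we also have $\sum|\Lambda_f(n)|^2n^{-\sigma}=(\log D)''(\sigma)+O(1)\sim(\sigma-1)^{-2}$ as $\sigma\downarrow1$. Karamata's Tauberian theorem gives
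$$\sum_{n\le x}\frac{|\Lambda_f(n)|^2}{n}\sim\frac12\log^2x.\tag{2.2}$$

**Explicit formula** [RS, §2]. Put $\tau_\rho=(\rho-\frac12)/i$. For $g\in C_c^\infty(\mathbb R)$ and $\hat g(z)=\int g(u)e^{izu}du$,
$$\sum_\rho m_\rho\hat g(\tau_\rho)=\frac1{2\pi}\int\hat g(t)\Omega(t)\,dt-\sum_n\frac{\Lambda_f(n)g(\log n)+\overline{\Lambda_f(n)}g(-\log n)}{\sqrt n}.\tag{2.3}$$
Here $\Omega(t)=2\Re(L_\infty'/L_\infty)(\frac12+it)=2\log(|t|+2)+O(1)$.

## 3. Pair correlation and parity

Let $\mathcal Z$ be the set of distinct zeros with $T<\gamma\le2T$. Divide it into orbits $\mathfrak z$ under $\rho\mapsto1-\bar\rho$. An orbit is either one point on the critical line or a *pair* off the line. Let $m(\mathfrak z)=\sum_{\rho\in\mathfrak z}m_\rho$.

Call a function $\ell$ on the orbits *admissible* if, for some $b>0$, it takes values in $[0,b]$ and equals $b$ on every pair.

**Lemma 2.** *Suppose that for each $\rho\in\mathcal Z$ we have a vector $v_\rho=x_\rho+iy_\rho$ in the complexification of a real Hilbert space, with*
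$$v_{1-\bar\rho}=x_\rho-iy_\rho,\qquad \|x_\rho\|^2-\|y_\rho\|^2\ge1 .$$
*Extend the inner product $(\cdot,\cdot)$ bilinearly. Then, for every admissible $\ell$,*
$$\sum_{\mathfrak z}\big(2\ell(\mathfrak z)m(\mathfrak z)-\ell(\mathfrak z)^2\big)\le\mathcal E:=\sum_{\rho,\rho'\in\mathcal Z}m_\rho m_{\rho'}(v_\rho,v_{\rho'})^2 .$$

*Proof.* The finite-rank operator
$$\mathsf A=\sum_\rho m_\rho\,v_\rho\otimes v_\rho=\sum_\rho m_\rho(x_\rho\otimes x_\rho-y_\rho\otimes y_\rho)$$
is real and symmetric, and $\operatorname{tr}\mathsf A^2=\mathcal E$.

For $0\le u<b$, let $\mathcal Z_u$ be the union of the orbits with $\ell(\mathfrak z)>u$. Let $\Pi_u$ be the orthogonal projection onto the span of the $x_\rho$ with $\rho\in\mathcal Z_u$. The two members of a pair have the same $x_\rho$, so the rank of $\Pi_u$ is at most the number of orbits in $\mathcal Z_u$.

Every zero outside $\mathcal Z_u$ is on the line, and so has $y_\rho=0$. Hence
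$$\operatorname{tr}(\mathsf A\Pi_u)=\sum_{\rho\in\mathcal Z}m_\rho\big(\|\Pi_ux_\rho\|^2-\|\Pi_uy_\rho\|^2\big)\ge\sum_{\rho\in\mathcal Z_u}m_\rho\big(\|x_\rho\|^2-\|y_\rho\|^2\big)\ge\sum_{\rho\in\mathcal Z_u}m_\rho .$$
Put $\mathsf B=\int_0^b\Pi_u\,du$. Integrating over $u$ gives $\operatorname{tr}(\mathsf{AB})\ge\sum\ell(\mathfrak z)m(\mathfrak z)$. The projections are nested, so
$$\operatorname{tr}\mathsf B^2=\int_0^b\!\!\int_0^b\operatorname{rank}\Pi_{\max(u,v)}\,du\,dv\le\sum_{\mathfrak z}\ell(\mathfrak z)^2 .$$
The lemma follows from $\operatorname{tr}\big((\mathsf A-\mathsf B)^2\big)\ge0$. ∎

**Proposition 3.** *Uniformly in admissible $\ell$,*
$$\sum_{\mathfrak z}\big(2\ell(\mathfrak z)m(\mathfrak z)-\ell(\mathfrak z)^2\big)\le\Big(\frac{13}6+o(1)\Big)N .$$

*Proof.* The analytic input is smoothed pair correlation as in [RS]. We include the short calculation.

*Choice of vectors.* Fix $\varepsilon,\delta>0$. Let $\eta$ be smooth, real and even, supported in $[-\frac14+\delta,\frac14-\delta]$, with $\int\eta^2=1$. Choose $g\in C_c^\infty(\mathbb R)$ such that $h=\hat g$ is real on $\mathbb R$, satisfies $h>1$ on $[1,2]$, and has $\int h^2<1+\varepsilon$. This is possible because such transforms are dense among real Schwartz functions.

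Put $h_\rho=h(\tau_\rho/T)$. For large $T$ we have $\Re h_\rho\ge1$ for all $\rho\in\mathcal Z$.

Consider the real Hilbert space of $v\in L^2(\mathbb R)$ with $v(-u)=\overline{v(u)}$. Its complexification is $L^2(\mathbb R)$, with bilinear form $(v,w)=\int v(u)w(-u)\,du$. Using the principal square root, set
$$v_\rho(u)=h_\rho^{1/2}\eta(u)e^{i\mathcal Lu\tau_\rho},\qquad K(z)=\int\eta(u)^2e^{i\mathcal Luz}du .$$
We have $\tau_{1-\bar\rho}=\overline{\tau_\rho}$ and $(v_\rho,v_\rho)=h_\rho$. So Lemma 2 applies, and
$$(v_\rho,v_{\rho'})^2=h_\rho h_{\rho'}K(\tau_\rho-\tau_{\rho'})^2 .$$

*Completing the sum.* Put $k=\eta^2*\eta^2\ge0$, and use the seminorm $\|S\|_k^2=\mathcal L^{-1}\int k(x/\mathcal L)|S(x)|^2dx$. Let
$$S(x)=\sum_\rho m_\rho h_\rho e^{ix\tau_\rho}=S_{\rm in}(x)+S_{\rm out}(x).$$
The sum is over all nontrivial zeros, and $S_{\rm in}$ is the part with $\rho\in\mathcal Z$. Each of the two parts is conjugated by $x\mapsto-x$. Therefore $\mathcal E=\|S_{\rm in}\|_k^2$ and
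$$\langle S_{\rm in},S_{\rm out}\rangle_k=\sum_{\rho\in\mathcal Z,\ \rho'\notin\mathcal Z}m_\rho m_{\rho'}h_\rho h_{\rho'}K(\tau_\rho-\tau_{\rho'})^2 .$$
Since $|\Im(\tau_\rho-\tau_{\rho'})|\le1$, integration by parts gives $K(\tau_\rho-\tau_{\rho'})^2\ll T^{1-4\delta}(1+|\gamma-\gamma'|)^{-4}$. The last sum is thus $O(T^{1-4\delta}\mathcal L^2)$, and $\mathcal E\le\|S\|_k^2+o(N)$.

*The prime side.* Apply (2.3) to the function $u\mapsto Tg(T(u-x))$. We have $\int h(t/T)^2(\Omega(t)-\mathcal L)^2dt\ll T$. By Plancherel's theorem, up to an error of $L^2(dx)$-norm $O(T^{1/2})$, the function $S(x)$ equals
$$T\mathcal L\,g(-Tx)-T\sum_{n\ge2}\frac{\Lambda_f(n)g(T(\log n-x))+\overline{\Lambda_f(n)}g(-T(\log n+x))}{\sqrt n}.$$
Only $n\ll T^{1-4\delta}$ contribute on the support of $k(x/\mathcal L)$. The terms are supported within $O(1/T)$ of the points $0$ and $\pm\log n$, so their supports are disjoint for large $T$. Using $\int|g|^2=\frac1{2\pi}\int h^2$ and then (2.2), we obtain
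$$\begin{aligned}\|S\|_k^2&=\frac{T\mathcal L}{2\pi}\Big(\int h^2\Big)\Big(k(0)+\frac2{\mathcal L^2}\sum_n\frac{|\Lambda_f(n)|^2}nk\Big(\frac{\log n}{\mathcal L}\Big)+o(1)\Big)\\&=N\Big(\int h^2\Big)\Big(k(0)+\int|u|k(u)\,du+o(1)\Big).\end{aligned}$$

After letting $T\to\infty$, let $\varepsilon\to0$ and let $\eta^2\to2\cdot\mathbf 1_{[-1/4,1/4]}$ in $L^2$. Then $k(u)\to\max(2-4|u|,0)$ uniformly, and the constant tends to $2+\frac16$. ∎

**Corollary 4.** *For every fixed $b\ge1$,*
$$4N^s\ge3N^{\rm odd}-\big(\tfrac16+o(1)\big)N,\tag{3.1}$$
$$6N^d\ge2N^s+\big(\tfrac{17}6-o(1)\big)N,\tag{3.2}$$
$$(2b-1)N_0^s\ge2bN-\tfrac12b^2(N-N^{\rm odd})-\big(\tfrac{13}6+o(1)\big)N.\tag{3.3}$$

*Proof.* First take $\ell=\min(m_\rho,3)$ on the line and $\ell=3$ on pairs. Let $n^{\rm odd},n^s,n^d$ be the contributions of an orbit to $N^{\rm odd},N^s,N^d$.

| Orbit | $m$ | $2\ell m-\ell^2$ | $n^{\rm odd}$ | $n^s$ | $n^d$ |
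|---|---|---|---|---|---|
| simple, on the line | $1$ | $1$ | $1$ | $1$ | $1$ |
| double, on the line | $2$ | $4$ | $0$ | $0$ | $1$ |
| order $j\ge3$, on the line | $j$ | $6j-9$ | $\le1$ | $0$ | $1$ |
| pair of simple zeros | $2$ | $3$ | $0$ | $2$ | $2$ |
| pair of order $j\ge2$ | $2j$ | $12j-9$ | $0$ | $0$ | $2$ |

In every row,
$$2\ell m-\ell^2\ge2m+3n^{\rm odd}-4n^s\qquad\text{and}\qquad2\ell m-\ell^2\ge5m-6n^d+2n^s .$$
Summing and applying Proposition 3 gives (3.1) and (3.2). The second inequality is modelled on the use of $(m-2)(m-3)\ge0$ in [CGG].

For (3.3), take $\ell=1$ at simple zeros on the line and $\ell=b$ on all other orbits. Each of the other orbits has $m-n^{\rm odd}\ge2$, so there are at most $\frac12(N-N^{\rm odd})$ of them. The sum in Proposition 3 is therefore at least
$$N_0^s+2b(N-N_0^s)-\tfrac12b^2(N-N^{\rm odd}).\qquad∎$$

It remains to prove a lower bound for $N^{\rm odd}$.

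## 4. Shifted convolution sums on average

Let $W_1,W_2,W_3$ be smooth functions supported in $[\frac18,8]$, and let $\frac12\le H\le Y$. For positive integers $a,b$ put
$$S^\pm_{a,b}=\sum_{m,n\ge1}\frac{\lambda(m)\overline{\lambda(n)}}{\sqrt{mn}}\,W_1\Big(\frac{am}Y\Big)\overline{W_2\Big(\frac{bn}Y\Big)}\,W_3\Big(\pm\frac{am-bn}H\Big).$$

**Proposition 5.** *There is an integer $d$, depending at most on $f$, such that for $Q\ge1$,*
$$\sum_{ab\le Q}|S_{a,b}^\pm|^2\ll(QY)^\varepsilon\,\frac{QH(Q+H)}{Y}\Big(1+\frac Y{Q^2}\Big)^{2\theta}\prod_{j=1}^3\|W_j\|_{C^d}^2 .$$

We use the spectral method of Blomer and Harcos [BH1, BH2], keeping track of each exceptional eigenvalue. We first state the facts needed. In $\mathrm{SL}_2(\mathbb R)$ write $\mathbf n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $\mathbf a(y)=\operatorname{diag}(y^{1/2},y^{-1/2})$.

**(a) The Kirillov model** ([BH1, §2], [BH2, §2]). For each smooth $W$ supported in $[\frac18,8]$, the representation generated by $f$ contains a smooth vector $\phi$ with
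$$\phi(\mathbf n(x)\mathbf a(y))=\sum_{m\ge1}\frac{\lambda(m)}{\sqrt m}W(my)e^{2\pi imx}.$$
It transforms under $\Gamma_0(q_0)$ by the nebentypus. For every left-invariant differential operator $\mathfrak D$, the function $\mathfrak D\phi$ decays rapidly at the cusps, and $\|\mathfrak D\phi\|_\infty\ll\|W\|_{C^d}$ for some $d=d(\mathfrak D)$.

**(b) The spectral basis** ([BH2, §§2.2–2.5]). Let $\varpi$ run over the spectrum of $\Gamma_0(q)$ with trivial character, with spectral measure $d\varpi$. This spectrum consists of:

- an orthonormal basis of Maass cusp forms, with eigenvalues $\frac14-\nu_\varpi^2$;
- orthonormal bases of holomorphic cusp forms, of even weights $2\nu_\varpi+1$;
- the Eisenstein series at $\frac12+\nu_\varpi$, with $\nu_\varpi\in i\mathbb R$.

Put $\theta_\varpi=|\nu_\varpi|$ for an exceptional Maass form, that is, one with eigenvalue below $\frac14$. Put $\theta_\varpi=0$ otherwise. Thus $\theta_\varpi\le\theta$.

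The raising and lowering operators give normalised vectors $u_{\varpi,k}$ of even weight $k$. These, with the constants and the antiholomorphic discrete series, give the spectral decomposition of $L^2(\Gamma_0(q)\backslash\mathrm{SL}_2(\mathbb R))$. The last two kinds have no Fourier coefficients of positive index. For $r\ge1$, the $r$th Fourier coefficient of $x\mapsto u_{\varpi,k}(\mathbf n(x)\mathbf a(y))$ is, with a suitable choice of phases,
$$\frac{c_\varpi(r)}{\sqrt r}\widetilde W_{k/2,\nu_\varpi}(ry),\qquad \widetilde W_{\kappa,\nu}(y)=\frac{W_{\kappa,\nu}(4\pi y)}{\{\Gamma(\frac12-\nu+\kappa)\Gamma(\frac12+\nu+\kappa)\}^{1/2}}.$$
Here $W_{\kappa,\nu}$ is the Whittaker function, and $c_\varpi(r)$ does not depend on $k$.

Write $B=1+|k|+|\nu_\varpi|$ and $\widetilde W=\widetilde W_{k/2,\nu_\varpi}$. By [BH1, (24)–(26)], restated in [BH2, §2.4], we have $\widetilde W(y)\ll B^{1+\theta_\varpi}y^{1/2-\theta_\varpi-\varepsilon}$. The recurrence $zW'_{\kappa,\nu}(z)=(\frac z2-\kappa)W_{\kappa,\nu}(z)-W_{\kappa+1,\nu}(z)$ then gives
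$$|\widetilde W(y)|+|y\widetilde W'(y)|\ll B^3y^{1/2-\theta_\varpi-\varepsilon}\qquad(0<y\le8).\tag{4.1}$$

**(c) The large sieve** ([DI, Theorems 2 and 7]). Up to bounded factors independent of $r$, the $c_\varpi(r)$ are the normalised Fourier coefficients in the large sieve inequalities of [DI]. For example, a Maass form with eigenvalue $\frac14+\kappa_j^2$ has $c_\varpi(r)$ proportional to $\rho_{j\infty}(r)/\sqrt{\cosh\pi\kappa_j}$ in their notation.

Put $C_\varpi(\xi)=\sum_{1\le r\le\xi}c_\varpi(r)$. For $K,Q,\xi,\mathcal X\ge1$, the two theorems give
$$\int_{|\nu_\varpi|\le K}|C_\varpi(\xi)|^2d\varpi\ll\xi^{1+\varepsilon}\Big(K^2+\frac\xi q\Big),\tag{4.2}$$
$$\sum_{q\le Q}\ \sum_{\varpi\text{ exceptional for }\Gamma_0(q)}\mathcal X^{2\theta_\varpi}|C_\varpi(\xi)|^2\ll(Q\xi)^\varepsilon\big(Q+\xi+\sqrt{\xi\mathcal X}\big)\xi .\tag{4.3}$$

*Proof of Proposition 5.* Conjugating and interchanging $(a,W_1)$ with $(b,W_2)$ reduces $S^-$ to $S^+$. Take $d$ large and normalise so that $\|W_j\|_{C^d}=1$. Let $\phi_1,\phi_2$ correspond to $W_1,W_2$ as in (a), and put
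$$\Phi(g)=\phi_1(\mathbf a(a)g)\,\overline{\phi_2(\mathbf a(b)g)},\qquad q=q_0ab .$$
The two characters cancel, so $\Phi$ is invariant under $\Gamma_0(q)$.

Left translation commutes with left-invariant operators. So the derivatives of $\Phi$ of order at most six are bounded uniformly in $a$ and $b$. Apply Parseval's identity to $\Phi$, to its sixth derivative along $\mathrm{SO}(2)$, and to its image under the cube of the Casimir operator. Since the quotient has volume $\ll q^{1+\varepsilon}$, we get
$$\sum_k\int B^{12}|\langle\Phi,u_{\varpi,k}\rangle|^2d\varpi\ll q^{1+\varepsilon}.\tag{4.4}$$

The $r$th Fourier coefficient of $x\mapsto\Phi(\mathbf n(x)\mathbf a(1/Y))$ is
$$\sum_{am-bn=r}\frac{\lambda(m)\overline{\lambda(n)}}{\sqrt{mn}}W_1\Big(\frac{am}Y\Big)\overline{W_2\Big(\frac{bn}Y\Big)}.$$
Expanding $\Phi$ spectrally therefore gives
$$S_{a,b}^+=\sum_k\int\langle\Phi,u_{\varpi,k}\rangle\sum_{r\ge1}\frac{c_\varpi(r)}{\sqrt r}\widetilde W\Big(\frac rY\Big)W_3\Big(\frac rH\Big)\,d\varpi .$$
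The expansion converges absolutely by (4.1), (4.2) and (4.4). By partial summation and (4.1), the sum over $r$ is
$$\ll B^3Y^{-1/2+\varepsilon}(Y/H)^{\theta_\varpi}\int_{H/8}^{8H}|C_\varpi(\xi)|\frac{d\xi}\xi .$$
Now use Cauchy's inequality, (4.4), and $\sum_kB^{-6}\ll(1+|\nu_\varpi|)^{-5}$. This gives
$$|S_{a,b}^+|^2\ll(QY)^\varepsilon\frac QY\int_{H/8}^{8H}\int\frac{(Y/H)^{2\theta_\varpi}|C_\varpi(\xi)|^2}{(1+|\nu_\varpi|)^5}\,d\varpi\,\frac{d\xi}\xi .$$

Sum over $ab\le Q$. Each level $q\le q_0Q$ occurs $O(Q^\varepsilon)$ times. By (4.2), the terms with $\theta_\varpi=0$ contribute $\ll(QY)^\varepsilon H(Q+H)$ to the sum of the double integrals.

For the exceptional terms take $\mathcal X=\max(1,Q^2/H)$. Then
$$(Y/H)^{2\theta_\varpi}\le\mathcal X^{2\theta_\varpi}(1+Y/Q^2)^{2\theta},\qquad\sqrt{\xi\mathcal X}\ll Q+H .$$
By (4.3), these terms contribute $\ll(QY)^\varepsilon H(Q+H)(1+Y/Q^2)^{2\theta}$. ∎

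## 5. The mollified second moment

Fix $0<\omega<25/214$. Let $F\in C_c^\infty(\mathbb R)$ be real, with $F(0)=1$ and $F(x)=0$ for $x\ge\omega$. Put
$$M(s)=\sum_{a\ge1}\frac{x_a}{a^s},\qquad x_a=\mu_f(a)F\Big(\frac{\log a}{\mathcal L}\Big).$$
This mollifier has length $T^{2\omega}$, and $\sum|x_a|^2/a\ll T^\varepsilon$.

**Theorem 6.** *Let $w$ be smooth and supported in $[\frac12,3]$. As $T\to\infty$, uniformly for bounded $z_1,z_2\in\mathbb C$,*
$$\frac1T\int w\Big(\frac tT\Big)L\Big(\frac12+\frac{z_1}{\mathcal L}+it\Big)\bar L\Big(\frac12+\frac{z_2}{\mathcal L}-it\Big)\big|M(\tfrac12+it)\big|^2dt\longrightarrow c(z_1,z_2)\int w,$$
*where*
$$c(z_1,z_2)=1+\int_0^1e^{-(z_1+z_2)y}dy\int_0^\infty(F'+z_1F)(F'+z_2F)\,dx .$$

*Proof.* We follow the arrangement of Young [Yo], as do [Be, AT]. Both sides are entire in $z_1,z_2$. By the maximum principle on tori $|z_1|=C$, $|z_2|=C+1$, we may assume $|z_1+z_2|\ge1$. In this proof write $\alpha=z_1/\mathcal L$ and $\beta=z_2/\mathcal L$.

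**Step 1: the approximate functional equation.** Put
$$\mathcal G(s)=e^{s^2}\Big(1-\frac{4s^2}{(\alpha+\beta)^2}\Big),\qquad g(s,t)=\frac{L_\infty(\frac12+\alpha+it+s)\bar L_\infty(\frac12+\beta-it+s)}{L_\infty(\frac12+\alpha+it)\bar L_\infty(\frac12+\beta-it)},$$
$$\mathcal V(x,t)=\frac1{2\pi i}\int_{(2)}g(s,t)\mathcal G(s)x^{-s}\frac{ds}s,\qquad \Sigma_{\alpha,\beta}(t)=\sum_{m,n}\frac{\lambda(m)\overline{\lambda(n)}\,\mathcal V(mn,t)}{m^{1/2+\alpha+it}\,n^{1/2+\beta-it}} .$$
Integrate $\Lambda(\frac12+\alpha+it+s)\bar\Lambda(\frac12+\beta-it+s)\mathcal G(s)/s$ along $\Re s=2$, move to $\Re s=-2$, and apply the functional equation. This gives
$$L(\tfrac12+\alpha+it)\bar L(\tfrac12+\beta-it)=\Sigma_{\alpha,\beta}(t)+\Xi(t)\Sigma_{-\beta,-\alpha}(t),\qquad\Xi(t)=\frac{X(\frac12+\alpha+it)}{X(\frac12-\beta+it)}.\tag{5.1}$$

Let $t\asymp T$. By (2.1), $\Xi(t)=e^{-z_1-z_2}+O(1/\mathcal L)$ and $(T\partial_t)^j\Xi\ll_j1$. Stirling's formula gives $(T\partial_t)^jg(s,t)\ll T^{2\Re s}e^{O(|s|)}$ for $-\frac14\le\Re s\le A$. Hence
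$$(x\partial_x)^{j_1}(T\partial_t)^{j_2}\mathcal V(x,t)\ll T^\varepsilon(1+x/T^2)^{-A}\qquad(x\ge1).\tag{5.2}$$
Expand $|M(\frac12+it)|^2=\sum_{a,b}x_a\bar x_b(ab)^{-1/2}(a/b)^{-it}$, and separate the terms with $am=bn$ from the others.

**Step 2: the terms with $am\ne bn$.** We treat the first term of (5.1). The second is handled identically, with $\Xi$ absorbed into $w$. We must bound $\sum x_a\bar x_b(ab)^{-1/2}\mathcal O_{a,b}$, where
$$\mathcal O_{a,b}=\sum_{am\ne bn}\frac{\lambda(m)\overline{\lambda(n)}}{\sqrt{mn}}\Psi(am,bn,am-bn),$$
$$\Psi(x,y,r)=\Big(\frac xa\Big)^{-\alpha}\Big(\frac yb\Big)^{-\beta}\int w\Big(\frac tT\Big)\Big(1+\frac ry\Big)^{-it}\mathcal V\Big(\frac{xy}{ab},t\Big)dt .$$

Restrict to $Q/2<ab\le Q$, where $Q\ll T^{4\omega}$. Use smooth partitions of unity to localise to $y\in[Y,2Y]$ and $\pm r\in[H,2H]$, with $H,Y\ge\frac12$. By repeated integration by parts in $t$ and by (5.2), everything outside the range
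$$H\le YT^{\varepsilon-1},\qquad Y\le T^{1+\varepsilon}Q^{1/2}\tag{5.3}$$
contributes $O(T^{-A})$ in total. There remain $O(\mathcal L^3)$ triples $(Q,Y,H)$. For these we have $am\in[Y/2,3Y]$, so we may insert a smooth cutoff to $x\in[Y/4,4Y]$.

Regard $x,y,r$ as independent variables. Since $T|r|/y\ll T^\varepsilon$, the localised weight satisfies
$$(x\partial_x)^{j_1}(y\partial_y)^{j_2}(r\partial_r)^{j_3}\Psi\ll T^{1+\varepsilon(1+j_1+j_2+j_3)},$$
uniformly in $a,b$. Apply Mellin inversion in $x/Y$, $y/Y$ and $|r|/H$. The localised part of $\mathcal O_{a,b}$ is then
$$\ll T^{1+\varepsilon}\int_{\mathbb R^3}(1+|\xi|T^{-\varepsilon})^{-A}\,|S^\pm_{a,b}(\xi)|\,d\xi .$$
Here $S_{a,b}^\pm(\xi)$ is formed with $W_j(u)=W_0(u)u^{i\xi_j}$, where $W_0$ is a fixed real smooth function, supported in $[\frac18,8]$ and equal to $1$ on $[\frac14,4]$. These weights do not depend on $a$ or $b$.

Apply Cauchy's inequality in $(a,b)$ and Proposition 5. By (5.3), each triple contributes
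$$\ll T^{1+O(\varepsilon)}\Big(\frac{QH(Q+H)}Y\Big)^{1/2}\Big(1+\frac Y{Q^2}\Big)^\theta\ll T^{1/2+O(\varepsilon)}Q\Big(1+\frac T{Q^{3/2}}\Big)^\theta\ll T^{\frac12+\theta+2\omega(2-3\theta)+O(\varepsilon)}.$$
For small $\varepsilon$ the exponent is less than $1$, because
$$\omega<\frac{25}{214}=\frac{1-2\theta}{4(2-3\theta)} .$$
So the terms with $am\ne bn$ contribute $o(T)$.

**Step 3: the terms with $am=bn$.** We expand the smooth weight $F$ as an integral, as is done for sieve weights in [GT, Appendix D]. Put $\tilde F(u)=\int F(x)e^{ux}dx$. Then
$$F(x)=\frac1{2\pi i}\int_{(C)}\tilde F(u)e^{-ux}du,\qquad\tilde F(u)\ll e^{\omega\Re u}(1+|u|)^{-A}\quad(\Re u\ge0).$$
For variables of positive real part define
$$\mathcal D(x,y,u,v)=\sum_{am=bn}\frac{\mu_f(a)\overline{\mu_f(b)}\lambda(m)\overline{\lambda(n)}}{a^{1/2+u}\,b^{1/2+v}\,m^{1/2+x}\,n^{1/2+y}} .$$
When all four real parts exceed $-\frac1{20}$, its Euler factor at $p$ is holomorphic and equals
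$$1+\frac{|\lambda(p)|^2}p(p^{-x}-p^{-u})(p^{-y}-p^{-v})+O(p^{-2+4\theta+1/5}).$$
Since $4\theta+\frac15<1$, it follows that
$$\mathcal D(x,y,u,v)=\mathcal A(x,y,u,v)\frac{D(1+x+y)D(1+u+v)}{D(1+x+v)D(1+y+u)},\tag{5.4}$$
with $\mathcal A$ holomorphic and bounded in that region. If $x=u>0$ and $y=v>0$, then $\mathcal D=1$, because $\mu_f$ is the Dirichlet inverse of $\lambda$. The quotient in (5.4) also equals $1$ there. Hence $\mathcal A(0,0,0,0)=1$.

For fixed $t$, the terms of $\Sigma_{\alpha,\beta}(t)|M(\frac12+it)|^2$ with $am=bn$ sum to
$$\frac1{(2\pi i)^3}\iiint\tilde F(u)\tilde F(v)\,\mathcal D\Big(\alpha+s,\beta+s,\frac u{\mathcal L},\frac v{\mathcal L}\Big)g(s,t)\mathcal G(s)\frac{ds}s\,du\,dv .$$
Take $\Re u=\Re v=\mathcal L/50$, and move $s$ to $\Re s=-1/100$. The denominators in (5.4) stay in the region of absolute convergence. The pole of $D(1+\alpha+\beta+2s)$ is cancelled by a zero of $\mathcal G$. The shifted integral is $\ll\mathcal L^2T^{(4\omega-1)/50}=o(1)$, so only the residue at $s=0$ matters.

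In that residue move to $\Re u=\Re v=C$, where $C>|z_1|+|z_2|+1$ is fixed. On these lines $\mathcal D\ll\mathcal L^4$, so the range $|u|+|v|>\mathcal L^{1/2}$ is negligible. In the remaining range, (5.4) gives
$$\mathcal D\Big(\alpha,\beta,\frac u{\mathcal L},\frac v{\mathcal L}\Big)=\frac{(z_1+v)(z_2+u)}{(z_1+z_2)(u+v)}\big(1+O(\mathcal L^{-1/2})\big).$$
Write $(u+v)^{-1}=\int_0^\infty e^{-(u+v)x}dx$, and put $J(z_1,z_2)=\int_0^\infty(F'+z_1F)(F'+z_2F)\,dx$. The residue then equals
$$\frac{J(-z_1,-z_2)}{z_1+z_2}+o(1),$$
uniformly in $t$. Adding the contribution of the second term of (5.1), we obtain
$$\frac{J(-z_1,-z_2)-e^{-z_1-z_2}J(z_1,z_2)}{z_1+z_2}+o(1).$$
Since $\int_0^\infty FF'=-\frac12$, we have $J(-z_1,-z_2)=J(z_1,z_2)+z_1+z_2$. So the last display equals $c(z_1,z_2)+o(1)$. ∎

## 6. Levinson's method counts zeros of odd order

The following bound is usually stated for all zeros on the line [Le, Co]. We need it for distinct zeros of odd order.

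**Proposition 7.** *Let $F$ be as in Section 5 and let $R>0$. Let $P$ be a real polynomial such that $P(0)=1$ and $P(y)+P(1-y)$ is a nonzero constant. Put $U(y)=e^{Ry}P(y)$ and*
$$c=\frac{1+U(1)^2}2+\int_0^\infty F'^2\int_0^1U^2+\int_0^\infty F^2\int_0^1U'^2 .\tag{6.1}$$
*Then $N^{\rm odd}\ge\big(1-R^{-1}\log c-o(1)\big)N$.*

*Proof.* **The auxiliary function.** For bounded $\sigma$ and $t\asymp T$, choose a holomorphic branch $\Theta=X^{-1/2}$. The function $Z=\Theta L$ is real on the critical line. Define
$$G=P\Big(\frac12-\frac1{\mathcal L}\frac d{ds}\Big)Z,\qquad V=G/\Theta .$$
The polynomial $P(\frac12-x)-P(\frac12)$ is odd, and derivatives of $Z$ of odd order are purely imaginary on the line. Hence
$$\Re G(\tfrac12+it)=P(\tfrac12)Z(\tfrac12+it),\qquad P(\tfrac12)\ne0.\tag{6.2}$$
By (2.1), $\Theta^{(j)}/\Theta=(\mathcal L/2)^j(1+O(1/\mathcal L))$. Leibniz's rule gives
$$V(s)=P\Big(-\frac1{\mathcal L}\frac d{ds}\Big)L(s)+O\Big(\frac1{\mathcal L}\sum_{j\le\deg P}\frac{|L^{(j)}(s)|}{\mathcal L^j}\Big).\tag{6.3}$$

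Put $\sigma_0=\frac12-R/\mathcal L$ and $\psi(s)=M(s+R/\mathcal L)$. Given a small $\varepsilon>0$, fix $\sigma_1$ so large that $|V-1|<\varepsilon$ and $|\psi-1|<\varepsilon$ on $\sigma=\sigma_1$ for all large $T$.

Choose $T_1\in[T,T+1]$ and $T_2\in[2T-1,2T]$ so that $V\psi$ has no zeros on the segments $\sigma_0\le\sigma\le\sigma_1$, $t=T_j$. Both $V$ and $\psi$ are $O(T^{O(1)})$ in fixed strips. By Jensen's formula, their arguments vary by $O(\mathcal L)$ along these segments [Ti, §9.4].

Let $n_0$ and $n_+$ count, with multiplicity, the zeros of $V$ with $T_1<t<T_2$ that lie on $\sigma=\frac12$ and in $\frac12<\sigma<\sigma_1$ respectively.

**Sign changes.** Write $V(\frac12+it)=p(t)V_1(t)$, where $p$ is a real polynomial of degree $n_0$ and $V_1$ has no zeros on $[T_1,T_2]$. Apply the argument principle to $V$ on $[\frac12,\sigma_1]\times[T_1,T_2]$, indenting the left side to exclude the zeros on it. As $t$ increases from $T_1$ to $T_2$, this gives
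$$\Delta\arg V_1=-2\pi n_+-\pi n_0+O(\mathcal L).$$
By (2.1), $\Delta\arg\Theta(\frac12+it)=\pi N+o(N)$.

It follows that the real-analytic function $\Re(\Theta V_1)$ changes sign at $\ge N-2n_+-n_0-o(N)$ distinct points. By (6.2), $P(\frac12)Z=p\cdot\Re(\Theta V_1)$. At most $n_0$ of these points are zeros of $p$, and each of the others is a zero of $Z$ of odd order. Therefore
$$N^{\rm odd}\ge N-2(n_++n_0)-o(N).\tag{6.4}$$

**The mean square.** The convergence in Theorem 6 is locally uniform, so we may differentiate in $z_1$ and $z_2$. In particular the error term in (6.3), multiplied by $\psi$, has mean square $O(\mathcal L^{-2})$ on $\sigma=\sigma_0$. For the main term, note that
$$P(-\partial_z)\big[e^{-zy}(F'(x)+zF(x))\big]_{z=-R}=F'(x)U(y)-F(x)U'(y).$$
Hence
$$P(-\partial_{z_1})P(-\partial_{z_2})c(z_1,z_2)\Big|_{z_1=z_2=-R}=1+\int_0^1\!\!\int_0^\infty\big(F'(x)U(y)-F(x)U'(y)\big)^2dx\,dy=c .$$
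Letting $w\ge\mathbf 1_{[1,2]}$ approach $\mathbf 1_{[1,2]}$, we obtain
$$\int_T^{2T}|V\psi(\sigma_0+it)|^2dt\le(c+o(1))T .$$

**Littlewood's lemma.** Apply [Ti, §9.9] to $V\psi$ on $[\sigma_0,\sigma_1]\times[T_1,T_2]$. Every zero counted by $n_+$ or $n_0$ is at distance at least $R/\mathcal L$ from the left side. By the concavity of the logarithm,
$$\frac{2\pi R}{\mathcal L}(n_++n_0)\le\int_{T_1}^{T_2}\log|V\psi(\sigma_0+it)|\,dt+O(\varepsilon T)\le\frac T2\log c+O(\varepsilon T)$$
for large $T$. Thus $2(n_++n_0)\le(R^{-1}\log c+O(\varepsilon))N$. Insert this in (6.4) and let $\varepsilon\to0$. ∎

## 7. Proof of Theorem 1

For short mollifiers, $P$ should be close to a step function [CFKLT]. We use a choice for which the integrals can be evaluated in closed form. Put
$$R=8,\qquad\omega_0=\frac{25}{214},\qquad\kappa=\sqrt{128/3},$$
$$P(y)=\frac{1+e^{-12}}{1+e^{24(y-1/2)}},\qquad F(x)=\frac{\sinh\kappa(\omega_0-x)}{\sinh\kappa\omega_0}\quad(0\le x\le\omega_0),$$
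and $F(x)=0$ for $x>\omega_0$.

We have $P(0)=1$, and $P(y)+P(1-y)$ is a nonzero constant. Approximate the odd function $P(\frac12+x)-P(\frac12)$ by odd polynomials and renormalise. This shows that $P$ is a $C^1[0,1]$-limit of polynomials allowed in Proposition 7. By dilating and smoothing, $F$ is an $H^1(0,\infty)$-limit of functions allowed in Section 5. The expression (6.1) is continuous in these norms, so it suffices to bound it for this $P$ and $F$.

We have $U(1)=e^{-4}$ and $U(y)=(1+e^{-12})e^4\varphi(y-\frac12)$, where
$$\varphi(x)=e^{8x}\varsigma(x),\qquad\varsigma(x)=(1+e^{24x})^{-1}.$$
The substitution $u=e^{24x}$ gives the beta integrals
$$I:=\int_{\mathbb R}\varphi^2=\frac1{24}\mathrm B\Big(\frac23,\frac43\Big)=\frac\pi{36\sqrt3},\qquad\int_{\mathbb R}e^{16x}\varsigma'^2=24\,\mathrm B\Big(\frac83,\frac43\Big)=\frac{320}3I .$$
Integration by parts then gives $\int_{\mathbb R}\varphi'^2=\frac{320}3I-64I=\kappa^2I$. Also $\int_0^\infty(F'^2+\kappa^2F^2)=\kappa\coth\kappa\omega_0$. Therefore
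$$c<1+(1+e^{-12})^2e^8\,I\,\kappa\coth\kappa\omega_0 .$$

Numerically, $I=0.050383\ldots$ and $\kappa\coth\kappa\omega_0=10.160\ldots$, and their product is less than $0.512$. Hence $c<0.513\,e^8<e^{8-0.667}$. Proposition 7 gives, for all large $T$,
$$N^{\rm odd}\ge0.08337\,N>\frac N{12}.$$

The margin over $\frac1{12}$ absorbs the $o(1)$ terms in Corollary 4. From (3.1) and then (3.2),
$$N^s>\frac14\Big(\frac14-\frac16\Big)N=\frac N{48},\qquad N^d>\frac16\Big(\frac1{24}+\frac{17}6\Big)N=\frac{23}{48}N .$$
Finally, (3.3) with $b=24/11$ gives
$$\frac{37}{11}N_0^s>\Big(\frac{48}{11}-\frac{24}{11}-\frac{13}6\Big)N=\frac N{66},$$
that is, $N_0^s>N/222$. ∎

## References

[AF] L. Alpöge and R. Furman, *More than two thirds of the zeta zeros are simple and on the critical line*, arXiv:2608.13637.

[AT] N. Andersen and J. Thorner, *Zeros of GL₂ L-functions on the critical line*, Forum Math. 33 (2021); arXiv:2004.03581.

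[Be] D. Bernard, *Modular case of Levinson's theorem*, Acta Arith. 167 (2015).

[BH1] V. Blomer and G. Harcos, *The spectral decomposition of shifted convolution sums*, Duke Math. J. 144 (2008).

[BH2] V. Blomer and G. Harcos, *Twisted L-functions over number fields and Hilbert's eleventh problem*, Geom. Funct. Anal. 20 (2010); arXiv:0904.2429.

[Bo] A. R. Booker, *Simple zeros of degree 2 L-functions*, J. Eur. Math. Soc. 18 (2016).

[BCK] A. R. Booker, P. J. Cho and M. Kim, *Simple zeros of automorphic L-functions*, Compos. Math. 155 (2019).

[Co] J. B. Conrey, *More than two fifths of the zeros of the Riemann zeta function are on the critical line*, J. reine angew. Math. 399 (1989).

[CFKLT] J. B. Conrey, D. W. Farmer, C.-H. Kwan, Y. Lin and C. L. Turnage-Butterbaugh, *Short mollifiers of the Riemann zeta-function*, arXiv:2508.11108.

[CG] J. B. Conrey and A. Ghosh, *Simple zeros of the Ramanujan τ-Dirichlet series*, Invent. Math. 94 (1988).

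[CGG] J. B. Conrey, A. Ghosh and S. M. Gonek, *Simple zeros of the Riemann zeta-function*, Proc. London Math. Soc. 76 (1998).

[dF] A. de Faveri, *Simple zeros of GL(2) L-functions*, arXiv:2109.15311.

[DI] J.-M. Deshouillers and H. Iwaniec, *Kloosterman sums and Fourier coefficients of cusp forms*, Invent. Math. 70 (1982).

[Fa] D. W. Farmer, *Mean value of Dirichlet series associated with holomorphic cusp forms*, J. Number Theory 49 (1994).

[GT] B. Green and T. Tao, *Linear equations in primes*, Ann. of Math. 171 (2010).

[Ha] J. L. Hafner, *Zeros on the critical line for Dirichlet series attached to certain cusp forms*, Math. Ann. 264 (1983).

[HB] D. R. Heath-Brown, *Simple zeros of the Riemann zeta-function on the critical line*, Bull. London Math. Soc. 11 (1979).

[HP] C. Hughes and A. Pearce-Crump, *A discrete mean-value theorem for the higher derivatives of the Riemann zeta function*, J. Number Theory 241 (2022); arXiv:2106.03005.

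[IK] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[KS] H. Kim and P. Sarnak, Appendix 2 to H. Kim, *Functoriality for the exterior square of GL₄ and the symmetric fourth of GL₂*, J. Amer. Math. Soc. 16 (2003).

[La] Y. Lamzouri, *A new proof that more than 2/3 of the zeros of the Riemann zeta function are simple and on the critical line*, arXiv:2609.02882.

[Le] N. Levinson, *More than one third of zeros of Riemann's zeta-function are on σ = 1/2*, Adv. Math. 13 (1974).

[MN] M. B. Milinovich and N. Ng, *Simple zeros of modular L-functions*, Proc. London Math. Soc. 109 (2014).

[Mo] H. L. Montgomery, *The pair correlation of zeros of the zeta function*, Proc. Sympos. Pure Math. 24 (1973).

[PC] A. Pearce-Crump, *The sixth moment of a degree two L-function of arbitrary level*, arXiv:2609.39706.

[RS] Z. Rudnick and P. Sarnak, *Zeros of principal L-functions and random matrix theory*, Duke Math. J. 81 (1996).

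[Ti] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., Oxford, 1986.

[Yo] M. P. Young, *A short proof of Levinson's theorem*, Arch. Math. 95 (2010).
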